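\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}\newcommand{\II}{\mathbf 1}
\newcommand{\C}{\mathcal C}\newcommand{\Sk}{\mathcal S}\newcommand{\Good}{\mathcal G}
\newcommand{\Hs}{\mathsf H}\newcommand{\ab}{\mathsf a}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Vor}{Vor}\DeclareMathOperator{\dist}{dist}

\title{Super-roughness of the dimer model with exponential weights\\ at zero temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the ground state of the dimer model on the hexagonal lattice when one of the three families of edges carries independent exponential weights; equivalently, disjoint geodesics at positive density in exponential last passage percolation. For every slope in the interior of the Newton polygon, we construct the infinite volume ground state and prove that it is super-rough: the variance of its height function at scale $\ell$ is at least $c(\log \ell)^2$. This is the order predicted by Toner and DiVincenzo. The proof uses a tropical form of Fock's parametrization, in which the ground states of all slopes are encoded by a random spanning tree of the spectral curve.
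\end{abstract}

\section{Introduction}

We study the dimer model with independent random weights, at zero temperature. Our main result is that, for exponential weights, the height function is \emph{super-rough}: its variance at scale $\ell$ is at least of order $(\log\ell)^2$. This holds for every non-degenerate slope, on tori and in infinite volume. It rests on a second result, a tropical version of Fock's parametrization in which the Jacobian coordinate of the random weights is exactly uniform.

The question comes from physics. For periodic weights, the height variance in a liquid phase is logarithmic~\cite{KOS}. Independent weights are expected to put the model in the glassy phase of Cardy and Ostlund~\cite{CO}, for which Toner and DiVincenzo~\cite{TD} predicted a squared logarithm. This has been tested numerically, on minimal matchings in~\cite{ZMS} and at positive temperature in~\cite{PRLSW}. Garban and Sep\'ulveda~\cite{GS} prove a logarithmic lower bound for related surfaces at high temperature; see also~\cite{DHP}. For dimers, \cite{BPZ,MT} treat weights which are constant along lines. Duits and Van Peski~\cite{DVP} introduce an integrable Aztec diamond with independent Gamma weights, and study its free energy and turning points. We know of no earlier proof of super-roughness for a dimer model with independent weights.

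Our starting point is the work of Boutillier and de Tili\`ere~\cite{BdT}. They show that arbitrary positive weights on the Aztec diamond are gauge equivalent to Fock's weights~\cite{Fock,BCdT}, given by an M-curve and a point $t$ of its real Jacobian, and they observe that the genus generically grows with the size. We work in this regime of growing genus.

Here is the setting. The hexagonal lattice has a black and a white vertex for each $z\in\ZZ^2$, the black vertex $z$ being joined to the white vertices $z$, $z+e_1$, $z+e_2$. A dimer configuration is thus a bijection $\pi$ of $\ZZ^2$ with $\pi(z)-z\in\{0,e_1,e_2\}$. Its fixed points are called \emph{holes}, and the other sites form disjoint up-right paths. The \emph{height function} is defined by $h(0)=0$ and
\begin{equation}\label{eq:height}
h(z+e_2)-h(z)=\II_{\{\pi(z-e_1)=z\}},\qquad h(z+e_1)-h(z)=-\II_{\{\pi(z-e_2)=z\}}.
\end{equation}
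A hole at $z$ costs $\omega_z$, where the $\omega_z$ are independent exponential variables of mean one, and the other edges cost nothing. Minimizing the cost amounts to maximizing the weight collected by the paths, as in~\cite{BGHH}.

Throughout, $L$ is a power of two. Repeat the weights of $[-L/2,L/2)^2$ periodically. A periodic configuration makes $Ls_1$ horizontal and $Ls_2$ vertical steps per period, where the \emph{winding} $s$ is a lattice point of $LN$, and $N=\{x_1,x_2\ge0,\ x_1+x_2\le1\}$. Let $\pi_s$ be the cheapest periodic configuration of winding $s$, and $h_s$ its height function. Write $\langle\,\cdot\,\rangle_\ell$ for the average over $y\in[0,\ell)^2\cap\ZZ^2$.

\begin{thm}\label{thm:main}
Let $x$ be in the interior of $N$, and $s_L=(\lfloor Lx_1\rfloor,\lfloor Lx_2\rfloor)$.
\begin{enumerate}
\item Almost surely, $\pi_{s_L}$ converges locally as $L\to\infty$.
\item There are $c>0$ and $\ell_0$ such that, for all $\ell\ge\ell_0$, the height function $h$ of this limit, and that of $\pi_{s_L}$ for every $L\ge\ell$, satisfy
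\[
\big\langle \Var\big(h(y)-h(0)\big)\big\rangle_\ell\ \ge\ \Var\big(h(0)-\langle h(y)\rangle_\ell\big)\ \ge\ c\,(\log\ell)^2 .
\]
\end{enumerate}
\end{thm}

We do not prove the matching upper bound. Positive temperature and other laws of the weights also remain open.

Loosely stated, our second result, Theorem~\ref{thm:fock}, says the following. Given the tropical spectral curve, the heights $(h_s(0))_s$ of all the ground states are encoded by a weighted uniform spanning tree of this curve. Reversing $n$ macroscopic branches of the tree is then a measure preserving transformation of the weights. We show that it moves the height at the origin by order $\log n$, through a martingale attached to Wilson's algorithm, while it hardly moves the average height in a box of size $n^C$. The second fact is the harder one; it comes from a proof that the ground state depends only on nearby weights, at a polynomial rate.

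\subsection*{Outline of the paper}
\begin{itemize}
\item Section~\ref{sec:def} defines the tropical spectral curve, the potentials and the Voronoi cell.
\item Section~\ref{sec:fock} states and proves the parametrization, Theorem~\ref{thm:fock}.
\item Section~\ref{sec:flat} gives the law of large numbers that we need, Proposition~\ref{prop:flat}.
\item Section~\ref{sec:local} proves locality, Proposition~\ref{prop:local}, and Point 1 of Theorem~\ref{thm:main}.
\item Section~\ref{sec:proof} proves Point 2.
\end{itemize}

\section{Definitions and first properties}\label{sec:def}

This section introduces the zero temperature counterparts of the spectral curve, of the functions in the kernel of the Kasteleyn operator, and of the Jacobian. The weights are $L$-periodic, real and \emph{generic}, that is, linearly independent over $\mathbb Q$. We write $u\wedge v=u_1v_2-u_2v_1$ and $u^\perp=(-u_2,u_1)$. The height $h(z)$ lives on the \emph{face} $z$, the hexagon whose upper right vertex is the white vertex $z$.

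\subsection{The tropical spectral curve}

\paragraph{Residual graph.} Orient the edges of $\pi$ from white to black, and the others from black to white. The cost of a directed path is the weight of its unmatched edges minus that of its matched edges. A cycle in the plane contains a hole edge, so by genericity,
\begin{equation}\label{eq:nocycle}
\text{no directed cycle in the plane has zero cost.}
\end{equation}

\paragraph{Gauge.} A configuration of winding $s$ has $L-s_1-s_2$ holes on each antidiagonal of the torus. If it has holes, they determine it, and any choice of one hole per antidiagonal is possible. Let $\mu_j$ be the smallest weight on the antidiagonal $z_1+z_2=j$, and $\Lambda=\sum_j\mu_j$. A \emph{gauge} transformation adds to the antidiagonals constants of sum zero; it changes no cost.

\paragraph{The curve.} Let $F(s)$ be the cost of $\pi_s$ per period. For $B\in\RR^2$, the \emph{minimizers at $B$} are the periodic configurations minimizing the modified cost, $\text{cost}-B\cdot s$. The \emph{cell} of $s$ is the set of $B$ at which $\pi_s$ is a minimizer. The boundaries of the cells form the \emph{tropical spectral curve} $\C$, which is dual to a subdivision of $LN$.

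\begin{lem}\label{lem:curve}
The subdivision consists of unimodular triangles, and of one triangle with base $\{s_1+s_2=L\}$ and height one, dual to the vertex $r=(-\Lambda,-\Lambda)$. Inside an edge of $\C$, other than the ray dual to the base, there are two minimizers; they differ along one cycle of the torus, called the \emph{wall}. At a vertex other than $r$ there are three minimizers, and the three walls form a theta graph.
\end{lem}
\begin{proof}
Let first $B=(-\lambda,-\lambda)$, so that the modified cost only depends on the holes. For $\lambda\le\Lambda$, the minimizers are the configurations without holes, together with one more if $\lambda=\Lambda$. For $\lambda>\Lambda$ all minimizers have holes, and by genericity the indicator vectors of their holes are collinear. So there are at most two, and they differ along a single cycle.

Let now $B_1\ne B_2$. The minimizers span a face of the matching polytope, so every circulation supported on their union has zero modified cost. In particular this union contains no antidiagonal zigzag. A rational circulation of zero homology vanishes on hole edges by genericity, so it is a combination of such zigzags, hence zero. Thus the cycle space of the union injects in the homology of the torus. The non-trivial components of the union are $2$-connected, and disjoint cycles have dependent classes. There is therefore at most one, a cycle or a theta graph. Two cycles of a theta graph with independent classes have intersection number $\pm1$.
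\end{proof}

So $F$ extends to a convex function, affine on each triangle. From now on we discard the ray dual to the base, and the lattice points inside the base. The other unbounded edges are the \emph{tentacles}. For $s_2=0$, the paths of $\pi_s$ fill the $s_1$ heaviest rows, and similarly for columns. The walls of the tentacles are thus the zigzags along rows and columns. We denote by $\Sigma$ the data of $F$ and of the sums of the weights in each row and column.

\paragraph{Laplacian.} Let $V$ be the set of interior lattice points of $LN$; the others form the \emph{boundary}. The cells of $V$ are the bounded ones, with areas $A_s$. An oriented edge $e$ of $\C$ has a cell $s$ on its left and a cell $s'$ on its right. Set $u_e=s'-s$ and $dm(e)=m(s')-m(s)$. If $e$ is bounded, it is the vector $\kappa_eu_e^\perp$ with $\kappa_e>0$. Write $\oint_s$ for the counterclockwise sum around the cell of $s$, and
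\[
Dm(s)=-\oint_s\kappa\,dm,\qquad D(m,m')=\sum_e\kappa_e\,dm(e)\,dm'(e),\qquad D(m)=D(m,m).
\]
Functions on $V$ are extended by zero. Let $G=D^{-1}$ on $\RR^V$, and $G_s=G(s,\cdot)$. By elementary geometry, affine functions are harmonic, $\partial A/\partial F=-D$, $DF=-2A$, and the distributional Laplacian $\Delta F$ gives mass $\kappa_e|u_e|^2$ to the segment dual to $e$.

\subsection{Potentials}

Let $\psi$ be a function on white vertices. An edge from the black vertex $z$ to $w$ is \emph{tight} if it maximizes $\psi(w)-\omega_z\II_{\{w=z\}}$ among the three edges at $z$. We call $\psi$ a \emph{potential for $\pi$} if the edges of $\pi$ are tight and every black vertex has at least two tight edges.

For $B\in\C$ there is a function $\psi_B$, unique up to a constant, which is a potential for the minimizers at $B$ and satisfies $\psi_B(z+Le_i)=\psi_B(z)+B_i$. Indeed, this is the max-plus eigenvector equation for the residual graph of a minimizer on the torus~\cite[Chapter 3]{BCOQ}. This graph is strongly connected, because the constant fractional matching $1/3$ minus $\pi$ is a positive circulation on it. It has no cycle of negative modified cost, and those of zero cost form one component. Moreover $\psi_B$ is continuous in $B$, and
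\begin{equation}\label{eq:eigen}
\psi_B(w)=\max\big[\psi_B(w')-\text{cost}(w\to w')\big],
\end{equation}
over directed paths in the plane from $w$ to the lifts of a wall at $B$; maximizing paths are tight. At $r$ we have $\psi_r(z)-\psi_r(z+e_i)=\mu_{z_1+z_2}$.

\paragraph{Ascending paths.} Let $\psi,\psi'$ be potentials for $\pi,\pi'$. From a white vertex $w_0$, define $z_i=\pi^{-1}(w_i)$, and let $w_{i+1}=\pi'(z_i)$ if this differs from $w_i$; otherwise let $w_{i+1}$ be another $\psi'$-tight neighbor of $z_i$. Along this path $\psi'-\psi$ is non-decreasing, and it is constant on a step only if the step is tight for both potentials. By~\eqref{eq:nocycle} the path is self-avoiding. Once it meets a line of $\pi\triangle\pi'$ it follows it, so $h'-h$ varies by $O(1)$ along the path. Exchanging the roles of the two pairs gives \emph{descending} paths.

We shall use the following fact twice, in the spirit of the Rad\'o--Kneser--Choquet theorem.

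\begin{lem}\label{lem:rot}
Let $\gamma_0,\dots,\gamma_n=\gamma_0$ be oriented crosscuts of a disc through a point $y$. Suppose that each $\gamma_i$, and each curve which follows $\gamma_i$ up to $y$ and $\gamma_{i+1}$ afterwards, is simple and leaves a fixed point $o$ on its right. Suppose that, seen from $o$, the start and the end of $\gamma_i$ are within an angle $\varepsilon$ of directions $-u_i$ and $u_i$, and that the angle $\alpha_i$ from $u_i$ to $u_{i+1}$ satisfies $|\alpha_i|<\pi-2\varepsilon$. Then $\sum_i\alpha_i=0$.
\end{lem}
\begin{proof}
Continue the argument seen from $o$ along $\gamma_i$, from $y$ to its start and its end, obtaining $a_i^-$ and $a_i^+$. By assumption $a_i^--a_i^+$ and $a_i^--a_{i+1}^+$ lie in $(0,2\pi)$. If $\theta_i$ is the argument of $u_i$ closest to $a_i^+$, it follows that $|a_i^--\theta_i-\pi|\le\varepsilon$, and then that $\theta_{i+1}-\theta_i=\alpha_i$.
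\end{proof}

\subsection{The Voronoi cell and spanning trees}

For $t\in\RR^V$, let $\Hs(t)$ be the point of $\ZZ^V-t$ minimizing $D$. It belongs to the Voronoi cell $\Vor$ of the lattice $\ZZ^V$, and is uniform in $\Vor$ when $t$ is uniform on $(\RR/\ZZ)^V$. Given $H\in\RR^V$, give each bounded oriented edge of $\C$ the length $\kappa_e(\frac12+dH(e))$, and let $\dist_H$ be the resulting directed distance.

An antisymmetric function $\xi$ on these edges is \emph{admissible} for $H$ if $|\xi|\le\frac12$ and $DH(s)=\oint_s\kappa\xi$ on $V$. Equivalently, $|\xi|\le\frac12$ and $\kappa(dH+\xi)$ is the gradient of a function $\varphi$ on the vertices of $\C$. Then $H\in\Vor$, since $D(H+m)-D(H)=\sum\kappa\,dm\,(dm-2\xi)\ge0$ for $m\in\ZZ^V$. Moreover, a path on which $\xi=\frac12$ is a geodesic, whose length is the increment of $\varphi$. Conversely, if $H\in\Vor$, taking $m=\pm\II_S$ shows that cycles have non-negative length, and $\varphi=-\dist_H(\cdot,v)$ gives an admissible $\xi$ for any root $v$. For almost every $H$, the geodesics to the root are unique and form a spanning tree $T$. Point 1 below is the known decomposition of the Voronoi cell by trees~\cite{ABKS,dJS}.

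\begin{lem}\label{lem:reverse}
Let $H$ be uniform in $\Vor$, and fix a root.
\begin{enumerate}
\item $T$ is the random spanning tree of $\C$ with conductances $1/\kappa_e$. Its complement $T^*$ is the spanning tree of the triangulation with conductances $\kappa_e$, wired on the boundary.
\item Let $\Sk$ be the union of the geodesics from a fixed set of vertices to the root. Then $H'(s)=H(s)+\int_\Sk\kappa\,dG_s$ is uniform in $\Vor$. Changing the sign of $\xi$ on $\Sk$ gives an admissible function for $H'$.
\end{enumerate}
\end{lem}
\begin{proof}
Up to a null set, the $H$ with a given $\Sk$ form the set $P_\Sk$ of those having an admissible $\xi$ equal to $\frac12$ on $\Sk$. For a spanning tree, $DP_T$ is a parallelepiped of volume $\prod_{e\notin T}\kappa_e$, whence Point 1. The last assertion of Point 2 is a summation by parts. It shows that $H\mapsto H'$ translates $P_\Sk$ onto $-P_\Sk$, and these sets tile $\Vor$.
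\end{proof}

Take $r$ as root. Define $W(b)\in\RR^V$ by $W(b)(s)=\int\kappa\,dG_s$, integrated along the geodesic from $b$ to $r$. Along a closed path, this integral is minus the winding number around the cell of $s$. So $\ab(b)=W(b)\bmod\ZZ^V$ does not depend on $H$; this is the tropical Abel map. We have
\begin{equation}\label{eq:W}
\Hs(t-\ab(b))=\Hs(t)+W(b),\qquad \frac{d}{d\tau}\dist_{\Hs(t+\tau G_s)}(b,r)\Big|_{\tau=0}=-W(b)(s).
\end{equation}

\section{Fock's parametrization at zero temperature}\label{sec:fock}

This section describes the weights in action-angle coordinates. It is a tropical counterpart of~\cite{KO,GK,Fock}; see~\cite{George} for a tropicalization of Fock's inverse transform. We need the law of $t$, and give a self-contained proof.

For a site $y$, let $\bar h_y$ be the harmonic extension of the boundary values of $s\mapsto h_s(y)$. It is determined by $\Sigma$, and is a function of $y_1$ plus a function of $y_2$. Set
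\[
Z_s(z)=h_s(z+e_1)+h_s(z+e_2)-h_s(z)-h_s(z+e_1+e_2).
\]
The space of weights is cut into finitely many open polyhedral \emph{cones}, on which the subdivision, the minimizers, and the tight edges at all vertices of $\C$ are constant.

\begin{thm}\label{thm:fock}
For generic weights there is $t\in\RR^V$ such that, for every $y$,
\[
H_y:=\big(h_s(y)-\bar h_y(s)-t_s\big)_{s\in V}=\Hs(t+\bar h_y).
\]
Denote by $T_y$, $W_y$ the tree rooted at $r$ and the function $W$ of $H_y$, and let $q=Dt$.
\begin{enumerate}
\item The weights are determined by $\Sigma$, $(\mu_j)$ and $t\bmod\ZZ^V$. On each cone, $L-1$ of the $\mu_j$, $2L-1$ of the row and column sums, $F|_V$ and $q$ are linear coordinates with integer Jacobian.
\item Let $\beta$ be the endpoint of the tentacle of the column (if $i=1$) or row (if $i=2$) through $y$. Then $s\mapsto h_s(y+e_i)-h_s(y)$ takes two values, one on each side of the path of $T_y$ from $\beta$ to $r$. For vertices $b$,
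\[
\psi_b(y+e_i)-\psi_b(y)=\dist_{H_{y+e_i}}(b,\beta)-\dist_{H_{y+e_i}}(b,r)+\mathrm{const}.
\]
\item On each cone, $\psi_b(y)-\psi_b(y')$ is an integer linear form in the weights. The form $(\psi_b-\psi_{b'})(y)-(\psi_b-\psi_{b'})(y')$, evaluated at $Z_s$, equals
\[
\big[W_y(b)-W_y(b')-W_{y'}(b)+W_{y'}(b')\big](s).
\]
\item For exponential weights, $t$ is uniform on $(\RR/\ZZ)^V$ conditionally on $\Sigma$ and $(\mu_j)$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: definition of $t$.} Parametrize an oriented edge $e$, with cells $s,s'$, by $B=B_0+\tau u_e^\perp$. The lifts of its wall are the level lines of $h_{s'}-h_s$. Orient them as in the residual graph of $\pi_s$. They then have direction $u_e$, and $h_{s'}-h_s$ is larger on their left. The \emph{index} of a lift is the mean of the values on its two sides. Translation by $Lv$ adds $u_e\wedge v$ to the index and $B\cdot v$ to $\psi_B$. So we can normalize $\psi_B$ to grow at rate $k$ on the lift of index $k$.

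Let $j=h_{s'}(w)-h_s(w)$. A directed path from the white vertex $w$ first meets the walls on a lift of index $j\pm\frac12$. By~\eqref{eq:eigen},
\[
\psi_B(w)=\max\big(a_-+(j-\tfrac12)\tau,\ a_++(j+\tfrac12)\tau\big),\qquad a_\pm\in[-\infty,\infty).
\]
Its derivative $k_w$ is non-decreasing, with values $j\pm\frac12$, and is constant if $w$ lies on a wall. If $e$ is bounded, let $j+\xi_w(e)$ be the mean of $k_w$.

Since $k_w-k_{w'}$ is the derivative of the continuous function $\psi_B(w)-\psi_B(w')$ on $\C$,
\[
q(s):=-\int_{\partial\,\mathrm{cell}(s)}k_w\,d\tau=Dh_\cdot(w)(s)-\oint_s\kappa\xi_w
\]
does not depend on $w$. With $t=Gq$, this says that $\xi_w$ is admissible for $H_w$. Hence $H_w\in\Vor$.

\emph{Step 2: $\xi_w$ leads to $r$.} Call $e$ \emph{outgoing} if $k_w=j+\frac12$ at its start, hence throughout. A tentacle oriented towards infinity is never outgoing. Indeed, for the tentacle of a row, directed paths never go down, so they meet the walls above the face $w$, at index $j-\frac12$. Columns are similar. We claim that from every vertex there is a path of outgoing edges to $r$.

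At a vertex $v\ne r$, take a tight directed path $\Pi$ from $w$, stopped at its first vertex $y$ on the lifted theta graph. Let $f$ be a face at $y$ bordering the last edge of $\Pi$, or the face $w$ if $\Pi$ is trivial. Some edge of the theta graph at $y$ borders $f$. The walls of the three edges leaving $v$ sum to zero, so two of them traverse this edge, in opposite directions. One of the two has $f$ on its right. Its lift through $y$ has index $j+\frac12$, so the corresponding edge of $\C$ is outgoing, and $\Pi$ stays tight along it. At the next vertex, stop $\Pi$ at the new theta graph and repeat.

If $r$ is never reached, then $\Pi,y,f$ eventually stabilize. We get a simple cycle of $\C$ all of whose walls pass through $y$ with $f$ on their right. Two consecutive edges of this cycle share a cell $s$, on the same side. Their walls are both tight at the common vertex, and both directed, or both anti-directed, for $\pi_s$. Following one up to $y$ and the other afterwards thus gives a simple curve, by~\eqref{eq:nocycle}. The two walls share the edge of $\pi_s$ at $y$, so this curve has $f$ on its right. But the directions $u_e$ turn by $\pm2\pi$ along the cycle, which contradicts Lemma~\ref{lem:rot}.

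\emph{Step 3: Points 1--3.} By Step 2, $\kappa(dH_w+\xi_w)$ is the gradient of $-\dist_{H_w}(\cdot,r)$. Integrating $k_y-k_{y'}$ from $r$ to $b$ gives
\begin{equation}\label{eq:psi}
(\psi_b-\psi_r)(y)-(\psi_b-\psi_r)(y')=\dist_{H_{y'}}(b,r)-\dist_{H_y}(b,r)+\int_r^b\kappa\,d(\bar h_y-\bar h_{y'}).
\end{equation}
Take $y=z$, $y'=z+e_1$, and for $b$ the endpoint $\beta$ of the tentacle of the row through $z$. The zigzag of this row is tight at $\beta$, so the left-hand side is $\omega_z-\mu_{z_1+z_2}$. Thus the weights are determined by $\Sigma$, $(\mu_j)$ and $(H_y)$.

The vertices of $\C$ and the $\kappa_e$ are integer linear forms in the weights. So are the increments of $\psi_b$, by summing along tight edges, and so is $\int_ek_w-\kappa_e/2$, by comparing $w$ with a vertex of the wall. There are $3L-2+2|V|=L^2$ coordinates in Point 1, and they determine generic weights. So they are linearly independent, and their Jacobian is an integer, since the terms $\kappa_e/2$ only depend on $\Sigma$. In particular $q$ varies freely. For generic weights, the minimizers defining $\Hs(t+\bar h_y)$ and the geodesics are therefore unique. Exactly one edge is then outgoing at each $v\ne r$. This proves the first assertion and Point 1.

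Let $\gamma$ be the path in Point 2. On the boundary, $h_\cdot(y+e_i)-h_\cdot(y)$ agrees with a two-valued function $m$ whose gradient is the unit flow $\II_\gamma$, extended along the tentacle. By Lemma~\ref{lem:reverse}, $\xi_y-\II_\gamma$ is admissible for $H_y+W_y(\beta)$. By uniqueness,
\[
h_\cdot(y+e_i)=h_\cdot(y)+m,\qquad H_{y+e_i}=H_y+W_y(\beta).
\]
Moreover $\xi_y-\II_\gamma$ equals $\frac12$ along $T_y$ oriented towards $\beta$. The gradient in $b$ of $\psi_b(y+e_i)-\psi_b(y)$ is $\kappa(\xi_{y+e_i}-\xi_y+\II_\gamma)$, which gives Point 2.

Differentiate~\eqref{eq:psi} in $q_s$ using~\eqref{eq:W}. For the above choice of $y,y',b$ we get
\[
\partial_{q_s}\omega_z=W_z(\beta)(s)-W_{z+e_1}(\beta)(s)=Z_s(z).
\]
For general $y,y',b$, we then get Point 3.

\emph{Step 4: continuity of $t$.} Let $\mathcal O$ be the open set of weights, generic or not, for which $F$ induces a subdivision as in Lemma~\ref{lem:curve}. We show that $t\bmod\ZZ^V$ extends continuously to $\mathcal O$. Let $\omega\in\mathcal O$ be in the closure of two cones, and let $\psi_B,k_w,q$ and $\psi'_B,k'_w,q'$ be the limits from these cones.

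Let $B$ be inside an edge. Only one component of the union of the minimizers at $B$ contains non-contractible cycles, for otherwise the winding would take three values there. So the walls from the two cones lie in one component. On it $\psi_B-\psi_B'$ is constant, say zero. Both functions are potentials for all minimizers, and each satisfies~\eqref{eq:eigen} with its own wall. Each is thus at least the other, and $\psi_B=\psi'_B$.

Hence the integer $J=k_w-k'_w$ does not depend on $w$. Taking $w$ on the first wall, then on the second, shows that $J$ is both non-increasing and non-decreasing along the edge. So it is a constant $J(e)$, which is zero on tentacles.

At a vertex $v\neq r$, for generic weights, the initial values of $k_w$ on the three edges leaving $v$ sum to $-\frac12$. In the limit this sum is at least $-\frac12$. Equality holds when $w$ is the trivalent white vertex of the theta graph, because then $k_w$ has no jumps. Using this vertex for each of the two cones, the sum of $J$ at $v$ is both $\le0$ and $\ge0$. Therefore $J=dm$ with $m\in\ZZ^V$, and $t-t'=m$.

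\emph{Step 5: Point 4.} We have $\partial F(s)/\partial\omega_z=1-h_s(z+e_2)+h_s(z+e_1)$. So, modulo gauge, $Z_s=\mathsf J\,\nabla_\omega F(s)$. Here $\mathsf J$ is the Fourier multiplier $(\zeta_1-1)(\zeta_2-1)/(\zeta_2-\zeta_1)$, set to zero when $\zeta_1=\zeta_2$. It is purely imaginary, so $\mathsf J$ is antisymmetric. Hence $Z_s$ is divergence-free, in the sense of distributions, on the space of gauge classes.

On this space the exponential law has density proportional to $e^{-F(0)}\Lambda_+^{L-1}$, a function of $\Sigma$. Let $\chi(\Sigma)$ be Lipschitz with compact support in $\mathcal O$, and $n\in\ZZ^V$. By Step 4, $\chi\, e^{2\pi in\cdot t}$ is Lipschitz. By Step 3, $Z_s$ preserves $\Sigma$ and moves $t$ at velocity $G_s$. Thus
\[
\EE\big[\chi(\Sigma)\,(Gn)(s)\,e^{2\pi in\cdot t}\big]=0\qquad\text{for all }s\in V.
\]
Since $G$ is invertible, $t$ is uniform given $\Sigma$. Given the gauge class, $(\mu_j)$ is uniform on the simplex $\{\mu_j\ge0,\sum\mu_j=\Lambda\}$, which only depends on $\Sigma$.
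\end{proof}

\section{Law of large numbers}\label{sec:flat}

From now on the weights are exponential. This section shows that ground states and potentials are flat, with a polynomial error. Define on $N$
\[
\sigma(x)=\Big(\sqrt{(1-x_1)(1-x_2)}-\sqrt{x_1x_2}\Big)^2 .
\]
It is smooth in the interior, with positive definite Hessian, see~\eqref{eq:hess}. The \emph{position} of a lattice point $s$ is $s/L$, and that of $B\in\C$ is $(\nabla\sigma)^{-1}(B/L)$, when defined. We fix a compact convex subset $K$ of the interior of $N$, enlarged when needed; constants $c,C$ depend on it. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(L^{-A})$ for every $A$.

\begin{prop}\label{prop:flat}
There is $c_0>0$ such that, w.o.p., the following holds for all $s$ and $B\in\C$ with positions in $K$.
\begin{enumerate}
\item $|F(s)/L^2-\sigma(s/L)|\le L^{-c_0}$, and the points of the cell of $s$ have position within $L^{-c_0}$ of $s/L$.
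\item For $|z|\le L$, $\ |h_s(z)-s\wedge z/L|\le L^{1-c_0}$ and $|\psi_B(z)-\psi_B(0)-B\cdot z/L|\le L^{1-c_0}$.
\end{enumerate}
\end{prop}

\subsection{Identification of the surface tension}

\begin{lem}\label{lem:qual}
For every $\epsilon>0$, w.o.p., $\sigma_L:=L^{-2}F(L\,\cdot)$ is within $\epsilon$ of $\sigma$ on $K$.
\end{lem}
\begin{proof}
\emph{Step 1: a volume bound.} Let $x_0=1-x_1-x_2$. We may assume that $|F(0)-L^2|\le L^{3/2}$. Then the density of the weights is $e^{-L^2+o(L^2)}$, and $0\le\sigma_L\le(1+o(1))x_0$ by convexity.

Use the coordinates of Theorem~\ref{thm:fock}, whose Jacobian is at least one in absolute value. The first $3L-2$ contribute a volume $e^{o(L^2)}$. Since $t=-H_0$, the vector $q$ ranges over a set of volume $\det D$. Now $\det D\,dF=dA$, and for given boundary values $F\mapsto A$ is injective, by Aleksandrov's comparison principle. So an event about $F$ has probability at most $e^{-L^2+o(L^2)}$ times the Lebesgue measure of the corresponding vectors $(A_s)$, maximized over the boundary values.

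Let $f$ be convex with $0\le f\le x_0$, and suppose that $\sigma_L$ is close to $f$ on compact sets. The Monge--Amp\`ere measure of $\sigma_L$ is $L^{-2}\sum A_s\delta_{s/L}$. Its mass in a small square is at most that of $f$ in the closed square, plus a small error. The set of $n$ non-negative numbers with sum at most $M$ has volume at most $(eM/n)^n$. The $O(\delta L^2)$ points at distance of order $\delta L$ from the boundary have total area $O(L^2/\delta^2)$, by convexity. They contribute $O(\delta\log(1/\delta))L^2$ to the logarithm of the volume, which is summable over dyadic $\delta$.

Let the squares shrink, using Lebesgue's differentiation theorem and Fatou's lemma. We find that small neighborhoods of $f$ have probability at most $e^{L^2a}$, for any
\[
a>-1+\int_N(1+\log\det\nabla^2f)=-\frac12+\int_N\log\det\nabla^2f,
\]
where $\nabla^2f$ is the almost everywhere Hessian. By compactness, it suffices to show that the right-hand side is negative for $f\ne\sigma$.

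\emph{Step 2: the variational problem.} Write $x_i=\sin^2(\theta_i/2)$ for $i=1,2$, and $\theta_3=\pi-\theta_1-\theta_2$. Then $\sigma=\sin^2(\theta_3/2)$, and
\begin{equation}\label{eq:hess}
\sigma_{11}=\frac{2\sin\theta_2}{\sin^3\theta_1},\quad \sigma_{22}=\frac{2\sin\theta_1}{\sin^3\theta_2},\quad \sigma_{12}=\frac{2\cos\theta_3}{\sin\theta_1\sin\theta_2},\quad \det\nabla^2\sigma=\frac{4\sin^2\theta_3}{\sin^2\theta_1\sin^2\theta_2}.
\end{equation}
The mean over $N$ of $\log\sin\theta_i$ is $\log2-1$ for $i=1,2$. It is $\log2-\frac32$ for $i=3$, as $\theta=\theta_1+\theta_2$ has density $(\sin\theta-\theta\cos\theta)/4$. Hence $\int_N\log\det\nabla^2\sigma=\frac12$.

Let $U=(\nabla^2\sigma)^{-1}$. We claim that the distributional Hessian of $f$ satisfies
\begin{equation}\label{eq:var}
\int_N\operatorname{tr}(U\operatorname{Hess}f)\le\int_N\operatorname{tr}(U\nabla^2\sigma)=1 .
\end{equation}
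By strict concavity of $\log\det$, this gives $\int\log\det\nabla^2f\le\frac12$, with equality only if $f-\sigma$ is affine. Then $0\le f\le x_0$ forces $f=\sigma$.

To prove~\eqref{eq:var} we use half-plane coordinates, as is done for Abreu's equation in~\cite{Don}. Let $\zeta=(\zeta_1,\zeta_2)$ be the apex of the triangle with base $[0,1]$ and base angles $\theta_1,\theta_2$. By~\eqref{eq:hess}, the metric $\nabla^2\sigma$ and $|d\zeta|^2$ are both proportional to
\[
\sin^2\theta_2\,d\theta_1^2+2\sin\theta_1\sin\theta_2\cos\theta_3\,d\theta_1d\theta_2+\sin^2\theta_1\,d\theta_2^2,
\]
and $\det\nabla^2\sigma=4/\zeta_2^2$. The cofactor matrix of $\nabla^2\sigma$ is divergence-free. So for compactly supported $\chi$, and $v=f-\sigma$,
\[
\int\chi\operatorname{tr}(U\operatorname{Hess}v)\,dx=\frac12\int v\,\mathcal L(\zeta_2^2\chi)\,d\zeta,\qquad \mathcal L=\operatorname{div}(\zeta_2^{-1}\nabla\,\cdot\,).
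\]
The operator $\mathcal L$ kills $1$, $\zeta_2^2$ and $\zeta_2^2/|\zeta|^3$. Take $\zeta_2^2\chi=\big(\zeta_2^2\min(1,R^3/|\zeta|^3)-\epsilon^2\big)_+$. Then $\mathcal L(\zeta_2^2\chi)=\nu_+-\nu_-$, with positive measures of equal mass $O(R)$. The measure $\nu_-$ lives on $|\zeta|=R$, where $-v\le\sigma=O(R^{-2})$. The measure $\nu_+$ lives on a curve which tends to $\partial N$ as $\epsilon\to0$. There $v\le x_0-\sigma$, which is continuous and vanishes on $\partial N$. Letting $\epsilon\to0$, then $R\to\infty$, so that $\chi\uparrow1$, gives~\eqref{eq:var}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:flat}}

All statements below hold w.o.p. Through~\eqref{eq:height}, fractional matchings correspond to real functions with $h(z+e_1)\le h(z)\le h(z+e_2)\le h(z+e_1)+1$. This class is stable under $\max$ and $\min$.

\paragraph{Step 1: an average of ground states is flat.} Fix $p\in\nabla\sigma(K)$ and $\epsilon=L^{-1/40}$. Let $\rho_s$ be the fraction of the disc of center $Lp$ and radius $\epsilon L$ covered by the cell of $s$. By Lemma~\ref{lem:qual}, $\rho$ is supported at distance at least $cL$ from $\partial(LN)$. Let $\phi=G\rho$. Since $DF=-2A$ and $0\le F\le2L^2$, we have $GA\le L^2$, so $\phi\le\epsilon^{-2}$. Comparing with affine functions, $\phi(s)\le C\epsilon^{-2}\dist(s,\partial (LN))/L$.

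Cut the range of $\phi$ at dyadic levels to write $\phi=\sum_\delta\phi_\delta$, with $O(\log L)$ terms. Here $\phi_\delta$ is supported at distance at least $c\delta L$ from $\partial(LN)$, and
\[
D(\phi_\delta)\le D(\phi,\phi_\delta)=\sum_s\rho_s\phi_\delta(s)\le C\epsilon^{-2}\delta.
\]
Near this support $|\nabla F|\le CL/\delta$ by convexity. So on it the numbers $\kappa_s=\sum_{e\ni s}\kappa_e$ satisfy $\max\kappa_s\le CL/\delta$ and, by integrating $\Delta F$, $\sum\kappa_s\le CL^2/\delta$.

The function $\Phi(t)=\frac12D(\Hs(t))$ is $\kappa_s/2$-Lipschitz in $t_s$. Apply McDiarmid's inequality to the coordinates in the support of $\phi_\delta$. For a given $a$, the values $\Phi(t\pm a\phi_\delta)$ are then within $M=L^{3/2}\log L/\delta$ of $\Phi(t)$. On the other hand,
\[
\Phi(t\pm a\phi_\delta)\le\Phi(t)\mp aD(\Hs(t),\phi_\delta)+\tfrac12a^2D(\phi_\delta).
\]
Taking $a=\epsilon\sqrt{M/\delta}$ gives $|D(\Hs(t),\phi_\delta)|\le C\epsilon^{-1}L^{3/4}\log L$. The same holds for each $t+\bar h_y$. Summing over $\delta$, $|\sum_s\rho_sH_y(s)|\le L^{4/5}$ for $|y|\le 2L$.

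The ranks of the row sums, and of the column sums, are uniform permutations. So $|\bar h_y(s)-s\wedge y/L|\le\sqrt L\log L$ on the boundary, hence everywhere. The fractional matching $\sum\rho_s\pi_s$ thus has height within $CL^{4/5}$ of a linear function. Its modified cost at $B=Lp$ is within $C\epsilon L^2$ of the minimum $R(B):=\min_s(F(s)-B\cdot s)$.

\paragraph{Step 2: Point 1.} We use subadditivity as in~\cite{DM}. For a box $Q$ of dyadic side $\ell$, let $\ell^2\nu_Q(x)$ be the minimal cost in $Q$ of a fractional matching equal to $(x_0,x_1,x_2)$ at all black vertices outside $Q$. It is convex in $x$, and $\ell$-Lipschitz in the weights for the Euclidean norm. By concentration for the exponential law, $\nu_Q$ is within $\ell^{-1/2}$ of its mean $\nu_\ell$, uniformly on $K$. Set
\[
\nu_\ell^*(p)=\min_{x\in K}(\nu_\ell(x)-p\cdot x),\qquad \sigma^*(p)=\min_{x\in N}(\sigma(x)-p\cdot x),
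\]
with $K$ large compared to the range of $p$ considered.

Let $L^{9/10}\le\ell\le L$, and tile the torus by boxes. Patching, and integrality of the matching polytope, give $R(Lp)/L^2\le\nu_\ell^*(p)+\ell^{-1/2}$. Conversely, in each box clamp the height function of Step 1 between its linear approximation $\pm\, c\dist(\cdot,\partial Q)$. This only changes a layer of width $CL^{4/5}$, and gives $R(Lp)/L^2\ge\nu_\ell^*(p)-L^{-c}$.

Taking $\ell=L$ and $\ell=L/2$ shows that $\nu_\ell^*$ converges at a polynomial rate. By Lemma~\ref{lem:qual} the limit is $\sigma^*$. By Legendre duality, for some $c_1>0$, the functions $\sigma_L$ and $\nu_Q$ are within $L^{-c_1}$ of $\sigma$ on $K$. Convexity then gives the claim on cells.

\paragraph{Step 3: potentials.} Let $B=Lp\in\C$ have position $x\in K$, and set
\[
g_B(z)=\min_{\varepsilon\in\{0,e_1,e_2\}}\big[\omega_z\II_{\{\varepsilon=0\}}-\psi_B(z+\varepsilon)+\psi_B(z)\big].
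\]
Its mean over the torus is $R(B)/L^2=\sigma^*(p)+O(L^{-c_1})$. Tile by boxes of side $\ell\asymp L^{1-c_1/5}$, with $c_1\le\frac14$. Let $g_Q$ and $p_Q$ be the means over $Q$ of $g_B$ and of the discrete gradient of $\psi_B$. Testing against the minimizer defining $\nu_Q(x')$, and summing by parts, gives
\[
g_Q\le\sigma(x')-x'\cdot p_Q+L^{-c_1}\qquad\text{for all }x'\in K .
\]
For $x'=x$, the slack in this inequality has mean $O(L^{-c_1})$ over the boxes, so it is at most $L^{-c_1/2}$ in every box. Varying $x'$ by $L^{-c_1/4}$ gives
\[
p_Q=p+O(L^{-c_1/4}),\qquad g_Q=\sigma^*(p)+O(L^{-c_1/4}).
\]

The increments of $\psi_B$ at $z$ are bounded above by $\omega_z-g_B(z)\ge0$. So $|\nabla\psi_B|$ has bounded mean on each box, and each box is surrounded by a nearby circuit on which $\psi_B$ varies by $O(\ell)$. By ascending and descending paths, $\psi_B-\psi_r$ satisfies the maximum principle, and $|\nabla\psi_r|\le1$. So $\psi_B$ oscillates by $O(\ell)$ on each box. Together with the estimate of $p_Q$, this gives flatness of $\psi_B$, with an error $O(L^{1-c_2})$, $c_2=c_1/5$.

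\paragraph{Step 4: heights.} Let $B=Lp$ be in the cell of $s$, and $B'=Lp'\in\C$. Let $x_Q$ be the mean step of $\pi_s$ on a box $Q$ of side $\asymp L^{1-c_2/2}$. We have
\[
g_{B'}(z)\le g_B(z)-(\psi_{B'}-\psi_B)(\pi_s(z))+(\psi_{B'}-\psi_B)(z).
\]
Averaging over $Q$ and using Step 3,
\[
\sigma^*(p')\le\sigma^*(p)-(p'-p)\cdot x_Q+O(L^{-c_2/2}).
\]
Now $\nabla\sigma^*(p)=-s/L+O(L^{-c})$, and the available $p'$ are $L^{-c}$-dense. So $x_Q=s/L+O(L^{-c})$ in every box. Since $h_s$ is Lipschitz, Point 2 follows.\qed

\section{Locality}\label{sec:local}

This section shows that the ground state at a site is determined by nearby weights. We first prove that it is stable under a change of slope, then compare two tori. Let $\Good$ be the event, determined by $\Sigma$, of Point 1 of Proposition~\ref{prop:flat}.

\subsection{Random walks and trees on the curve}

On $\Good$ we consider the two dual networks of Lemma~\ref{lem:reverse}. Balls and distances refer to positions. Balls are centered in $K$, with radii between $CL^{-c_0}$ and $c$. The next lemma is Moser's argument combined with the Courant--Lebesgue lemma.

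\begin{lem}\label{lem:walk}
In both networks, a $1/\varrho$-Lipschitz function of the position has energy at most $C$ on a ball of radius $4\varrho$. If $f$ is positive and superharmonic on the annulus of radii $\varrho,4\varrho$, then the annulus of radii $2\varrho,3\varrho$ contains a circuit around the center on which $\max f\le C\min f$.
\end{lem}
\begin{proof}
In both cases the energy is at most $C(\varrho L)^{-2}\sum\kappa_e|u_e|^2$. The sum is an integral of $\Delta F$, so it is $O(\varrho^2L^2)$. Let $\chi$ be a cutoff equal to one near the middle annulus. Testing superharmonicity against $\chi^2/f$ bounds the energy of $\log f$ there by that of $\chi$. On the dual network, each level of the distance to the center defines a cut, hence a circuit. Average over the levels the variation of $\log f$ along this circuit. By Cauchy--Schwarz and the first assertion, the average is bounded.
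\end{proof}

With the maximum principle, this gives Harnack's inequality. Applied to a hitting probability, it gives Beurling's estimate: a walk crossing the annulus hits any connected set crossing it with probability at least $c$.

\begin{lem}\label{lem:tree}
Let $L^{-c_0/2}\le\varrho<\varrho'\le c$, and consider concentric balls with these radii. With probability at least $1-C(\varrho/\varrho')^c$, all vertices of the small ball are connected by $T$ within the large ball, and no path of $T$ with both ends outside the large ball enters the small one.
\end{lem}
\begin{proof}
By planar duality, the second property follows from the first one for $T^*$, with radii $2\varrho$ and $\varrho'/2$. The first one is increasing, so it suffices to prove it, in either network, for the wired tree of the large ball~\cite[Chapters 4, 10]{LP}. We follow Schramm~\cite{Sch}.

Let $\eta=(\varrho/\varrho')^{c'}$ with $c'$ small. Run Wilson's algorithm~\cite{Wil} from the center, then from an $\eta\varrho$-net of the ball of radius $3\varrho$. By Beurling's estimate, all these walks join the first branch inside the large ball, except with probability $C\eta^{-2}(\varrho/\varrho')^c$.

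At stage $j\ge1$, use a $2^{-j}\eta\varrho$-net of the ball of radius $\varrho(1+2^{1-j/2})$. Each walk hits the current tree before moving by $\varrho\,2^{-1-j/2}$, except with probability $C\exp(-c2^{j/2}/\eta)$. When the mesh reaches $CL^{-c_0}$, use all remaining vertices of the small ball. There are at most $L^2$ of them, and at that stage $2^{j/2}/\eta\ge cL^{c_0/4}$. A union bound concludes.
\end{proof}

\subsection{Dependence on nearby weights}

The \emph{increments at $y$} of a function on $\ZZ^2$ are its increments from $y$ to $y+e_1$ and $y+e_2$. Say that $(y,x,\varrho)$ is \emph{stable} if the increments at $y$ of $h_s$, and those of $\psi_B$, are the same for all $s$ and $B\in\C$ with position within $\varrho$ of $x$.

\begin{lem}\label{lem:stable}
For $x\in K$ and $\varrho\ge L^{-c_0/2}$, the triple $(y,x,\varrho)$ is stable with probability at least $1-C\varrho^c$.
\end{lem}
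\begin{proof}
Condition on $\Sigma\in\Good$, so that each $H_y$ is uniform in $\Vor$. For heights, use Point 2 of Theorem~\ref{thm:fock} and Lemma~\ref{lem:tree}.

For potentials, the difference $k_{y+e_i}-k_y$ has constant sign along each edge, so it suffices to consider vertices $b$. We must show that $\dist_H(b,\beta)-\dist_H(b,r)$ is constant on the ball of radius $2\varrho$, for $H$ uniform. By Lemma~\ref{lem:reverse}, we can realize $H$ as follows: take a tree $T$ rooted at a vertex $v$ next to $x$, and reverse its branches from $\beta$ and $r$.

With probability $1-C\varrho^c$, all these $b$ are connected to $v$ within the ball of radius $\sqrt\varrho$, and the path of $T$ between $\beta$ and $r$ avoids that ball. Let $p$ be the branch point of $v,\beta,r$. The paths of $T$ from $b$ to $\beta$ and to $r$ then both pass through $p$. The admissible function of $H$ equals $\frac12$ along them, so they are geodesics. The difference of distances is therefore the same at $b$ and at $p$.
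\end{proof}

\begin{lem}\label{lem:sandwich}
Consider weights of periods $L$ and $2L$ which agree on $[-L/2,L/2)^2$ and both satisfy the conclusions of Proposition~\ref{prop:flat}. If $(0,x,\varrho)$ is stable for the first, then $(0,x,\varrho-2L^{-c_0/2})$ is stable for the second, with the same increments.
\end{lem}
\begin{proof}
Let $\pi',\psi'$ be a minimizer and its potential for the second weights, with position $x'$ in the smaller ball. Let $\pi,\psi$ be such a pair for the first weights, with position $x''$ at distance about $L^{-c_0/2}$ from $x'$. Follow an ascending path from near $0$ until it leaves the disc of radius $L/4$, at $z$. By flatness,
\[
|(x'-x'')\wedge z|\le CL^{1-c_0},\qquad(\nabla\sigma(x')-\nabla\sigma(x''))\cdot z\ge-CL^{1-c_0}.
\]
So $z$ has direction $x'-x''$, up to $o(1)$. A descending path leaves in the opposite direction. We view both as paths on the triangular lattice of white vertices, and we let $x''$ go once around $x'$.

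Suppose that the increments of $h'$ at $0$ differ from the stable ones. Let $\pi=\pi_s$, where $s$ follows a closed path of the triangulation. The line of $\pi_s\triangle\pi'$ through the white vertex $0$ consists of a descending and an ascending path. Its step out of $0$ does not depend on $s$. Two consecutive $\pi_s$ share a potential $\psi$, and $\psi'-\psi$ is non-decreasing along both lines. If the backward part of one line met the forward part of the other, we would get a cycle which is alternating for $\pi'$ and tight for $\psi'$. This is excluded by~\eqref{eq:nocycle}. Lemma~\ref{lem:rot} then gives a contradiction, since the exit direction turns by $2\pi$.

Suppose that an increment of $\psi'$ differs from the stable one. Let $\psi=\psi_B$, where $B$ moves continuously along a closed path of $\C$. We can normalize so that $\psi'-\psi_B$ takes the values $0$ and $a>0$ at two fixed adjacent sites. Join the descending path from the first site to the ascending path from the second. These paths lie in $\{\psi'-\psi_B\le0\}$ and $\{\psi'-\psi_B\ge a\}$. So they are disjoint, also when they correspond to two close values of $B$. Lemma~\ref{lem:rot} again gives a contradiction.
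\end{proof}

For dyadic $R\le L$, the \emph{$R$-torus at $y$} is obtained by repeating the weights of $y+[-R/2,R/2)^2$. Apply Lemma~\ref{lem:stable} to it, and Lemma~\ref{lem:sandwich} to the periods $R,2R,\dots,L$. This gives the following.

\begin{prop}\label{prop:local}
There is $c_3>0$ such that, for $x\in K$, $R\le L$ and $\varrho\ge R^{-c_3}$:
\begin{enumerate}
\item the event that $(y,x,2\varrho)$ is stable in the $R$-torus at $y$ has probability at least $1-C\varrho^c$;
\item on this event, except with probability $O(R^{-A})$ for every $A$, the triple $(y,x,\varrho)$ is stable for the $L$-periodic weights, with the same increments.
\end{enumerate}
\end{prop}

Take $R=L/4$ and $\varrho=R^{-c_3}$, for the periods $L$ and $2L$. The increments of $h_{s_L}$ and $h_{s_{2L}}$ at a fixed site then agree with probability $1-O(L^{-c})$. Point 1 of Theorem~\ref{thm:main} follows by the Borel--Cantelli lemma.

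\section{Super-roughness}\label{sec:proof}

We now prove Point 2 of Theorem~\ref{thm:main}. It suffices to treat $s=s_L$ with $L\ge\ell$, since heights in a fixed box are bounded and converge. Fix a small $\varrho_0>0$. For $\delta\ll\varrho_0$, let $\Omega$ be the set of vertices of $\C$ at distance between $\delta/2$ and $2\varrho_0$ from $x$. From now on, $W_y(b)$ stands for its coordinate $s$.

\subsection{Average heights are insensitive to the Abel map}

\begin{prop}\label{prop:avg}
There are $c,C$ such that, for $L\ge\ell\ge\delta^{-C}$,
\[
\EE\Big[\II_\Good\max_{b,b'\in\Omega}\big\langle W_y(b)-W_y(b')\big\rangle_\ell^2\Big]\le\delta^{-C}\ell^{-c}.
\]
\end{prop}
\begin{proof}
Cover the annulus by overlapping balls $U$ of radius $\epsilon=\delta^{C_1}$, with $C_1$ large. By chaining, it suffices to treat $b,b'$ in one ball $U$. All expectations are restricted to $\Good$.

Close the path of $T_y$ from $b$ to $b'$ by the path crossing the triangles met by a straight segment from $b'$ to $b$. Let $n_y(b,b')$ be the winding number of this loop around $s$. By~\eqref{eq:W}, $\EE[W_y(b)\mid\Sigma]=0$. Hence
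\[
W_y(b)-W_y(b')=\EE[n_y(b,b')\mid\Sigma]-n_y(b,b').
\]

\emph{Step 1: moments.} The integer $n_y(b,b')$ is, up to sign, the algebraic number of crossings of the segment by the branch of $T_y^*$ from $s$ to the boundary. Each passage of this simple path through $3U$ contributes at most one, and only if it meets $2U$. So $N_y=\max_{b,b'\in U}|n_y(b,b')|$ is at most the number of crossings of $3U\setminus2U$ by the random walk from $s$.

The distance to a side of $N$ is a non-negative martingale for this walk. From a point close enough to a side, the walk thus reaches the boundary before $2U$ with probability at least $\frac12$. By a chain of $O(\log(1/\epsilon))$ Harnack inequalities, it does so from $\partial(3U)$ with probability at least $\epsilon^C$. Hence $\|N_y\|_4\le\delta^{-C}$. By interpolation, it now suffices to prove the estimate in $L^1$.

\emph{Step 2: pinning.} Call $y$ a \emph{pin} if the increments of $h_{s'}$ at $y$ are the same for all $s'$ in $3U$, and differ from those of $h_s$. By Point 2 of Theorem~\ref{thm:fock}, a path of $T_y$ then separates $s$ from $3U$. The branch of $T_y^*$ cannot cross it, so $N_y=0$.

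The increments of $h_{s'}$ have mean $(-s_2',s_1')/L$. So by Proposition~\ref{prop:local}, for $C_1$ large, a site is recognized as a pin in its $R$-torus with probability at least $c\delta$. The recognition is wrong with probability $O(R^{-A})$. Let $\tau\in(0,\frac12)$, and try $C\delta^{-1}\log(1/\tau)$ sites with disjoint $R$-boxes. We obtain $R_1\le(\delta\tau)^{-C}$, and a rule using only the weights within distance $R_1$ of $y$, which finds a pin $y'$ within that distance with probability at least $1-\tau$.

By Point 3 of Theorem~\ref{thm:fock}, $n_y(b,b')$ is then, up to sign, the linear form
\begin{equation}\label{eq:form}
(\psi_b-\psi_{b'})(y)-(\psi_b-\psi_{b'})(y')
\end{equation}
evaluated at $Z_s$. By genericity, the value of an integer form at $\omega$ determines the form.

\emph{Step 3: fixed vertices.} Let $b,b'$ be the vertices closest to two fixed positions. Apply Proposition~\ref{prop:local} to all sites within distance $R_1$ of $y$. With probability $1-2\tau$, the form~\eqref{eq:form} is determined by the weights within a distance $R_2\le(\delta\tau)^{-C}$, and involves only those. Apply the proposition again, to $h_s$ in that box. We see that $n_y(b,b')$ equals, with probability $1-3\tau$, a function of the weights within a distance $R_3\le(\delta\tau)^{-C}$ of $y$.

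Truncate this function at level $\tau^{-1/4}$. Use Step 1, and independence at distance $3R_3$ on the torus. We get that $\langle n_y(b,b')\rangle_\ell$ is within $\delta^{-C}\tau^{1/4}+C\tau^{-1/4}R_3/\ell$ of a constant in $L^1$. By translation invariance of the conditional law of $T_y$, its conditional mean given $\Sigma$ is $\EE[n_y(b,b')\mid\Sigma]$. Choosing $\tau$ a small power of $\ell$,
\begin{equation}\label{eq:fixed}
\EE\big|\langle W_y(b)-W_y(b')\rangle_\ell\big|\le\delta^{-C}\ell^{-c_4},
\end{equation}
for some $c_4>0$.

\emph{Step 4: all vertices.} Cover $U$ by $O(\epsilon'^{-2})$ small balls of radius $\epsilon'=\ell^{-c_5}$, with $c_5$ small compared to $c_4$. By~\eqref{eq:fixed} and a union bound, the estimate holds simultaneously for the central vertices of these balls. It remains to treat $b,b'$ in the same small ball.

By~\eqref{eq:form}, $n_y(b,b')=0$ for all such $b,b'$, provided that $y$ has a pin within distance $R_1$, and that all sites within distance $R_1$ of $y$ are stable for this small ball. Use Proposition~\ref{prop:local} with $R=\ell^{1/2}$, and Chebyshev's inequality for the local events of that proposition. The fraction of unstable sites in the box enlarged by $R_1$, maximized over the small balls, has expectation at most
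\[
C\epsilon'^{\,c}+C\epsilon'^{-2}(R/\ell+1/R)\le\ell^{-c}.
\]
By Cauchy--Schwarz and Step 1, the maximum of $\langle|n_y(b,b')|\rangle_\ell$ over all such pairs has expectation at most $\delta^{-C}(\tau+R_1^2\ell^{-c})^{1/2}$. The same bound follows for the conditional means. Taking for $\tau$ a smaller power of $\ell$ ends the proof.
\end{proof}

\subsection{The martingale of Wilson's algorithm}

Work on $\Good$. Let $\Sk_0$ be the union of the branches of $T_0$ starting outside the annulus of center $x$ and radii $\delta,\varrho_0$. Let $b_1,\dots,b_n$ be a $\delta^3$-net of this annulus, chosen from $\Sigma$, with $n\le C\delta^{-6}$. Let $\Sk_i$ be obtained from $\Sk_{i-1}$ by adding the branch from $b_i$, which joins it at a vertex $b_i'\in\Omega$. Set
\[
Q=\int_{\Sk_n\setminus\Sk_0}\kappa\,dG_s .
\]

\begin{prop}\label{prop:mart}
For $\delta$ small and $L\ge\delta^{-C}$, on $\Good$, $\ \EE[Q^2\mid\Sigma]\ge c\log^2(1/\delta)$.
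\end{prop}
\begin{proof}
Generate the branches by Wilson's algorithm. The set $\Sk_0$ joins the cell of $s$ to $r$, so the erased loops do not wind around this cell. Hence $Q$ is also the sum of $\kappa\,dG_s$ over all steps of the walks from $b_1,\dots,b_n$. An edge is chosen with probability proportional to $1/\kappa_e$, and $dG_s$ sums to zero around a triangle. This sum is therefore a martingale.

Let $\Gamma^{\Sk}$ be the Green function of the curve, killed on $\Sk$. In Wilson's algorithm the number of steps taken from a vertex $v$ does not depend on the order of the walks. Starting from $v$ shows that the expected number needed to complete $\Sk$ is $\Gamma^{\Sk}(v,v)\sum_{e\ni v}1/\kappa_e$. Consequently,
\begin{equation}\label{eq:qv}
\EE[Q^2\mid\Sigma]=\sum_v\EE\big[\Gamma^{\Sk_0}(v,v)-\Gamma^{\Sk_n}(v,v)\mid\Sigma\big]\sum_{e\ni v}\kappa_e\,dG_s(e)^2 .
\end{equation}
All terms are non-negative. Keep the $v$ at distance between $2\delta$ and $\varrho_0/2$ from $x$. By Lemma~\ref{lem:walk}, a logarithmic cutoff $\chi$ across this annulus has energy $O(1/\log(1/\delta))$. Since $D(G_s,\chi)=1$, the energy of $G_s$ in this annulus is at least $c\log(1/\delta)$.

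Fix such a $v$. By Lemma~\ref{lem:tree}, $\Sk_0$ stays at distance $\delta^2$ from $v$ with probability at least $\frac12$. Assume that it does. Let $M$ be the maximum of $\Gamma^{\Sk_0}(\cdot,v)$ outside the ball of radius $C\delta^3$ around $v$. Its energy outside that ball is at most $M$, so the same cutoff argument gives $M\ge c\log(1/\delta)$. By Lemma~\ref{lem:walk} and the maximum principle, $\Gamma^{\Sk_0}(\cdot,v)\ge cM$ on the ball of radius $C\delta^3/4$. By Beurling's estimate, for $C$ large, the walk from $v$ hits $\Sk_n$ inside this ball with probability at least $\frac12$. Thus
\[
\Gamma^{\Sk_0}(v,v)-\Gamma^{\Sk_n}(v,v)\ge c\log(1/\delta).
\]
Inserting the two bounds in~\eqref{eq:qv} ends the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}, Point 2}

On $\Good$, define $H^i=H_0+\int_{\Sk_i}\kappa\,dG$ and $t^i=-H^i\bmod\ZZ^V$; off $\Good$ let $t^i=t$. By Lemma~\ref{lem:reverse}, each $t^i$ is uniform given $\Sigma$ and $(\mu_j)$. By Theorem~\ref{thm:fock}, the weights $\omega^i$ with data $\Sigma,(\mu_j),t^i$ are again independent exponentials.

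On $\Good$ we have $t^i=t^{i-1}-\ab(b_i)+\ab(b_i')$. The point $\hat t^{\,i}=t^i+\ab(b_i)$ is also uniform, because $b_i$ only depends on $\Sigma$. Let $\hat W^i_y$ be the functions $W_y$ of the corresponding weights. Since $t^i=\hat t^{\,i}-\ab(b_i)$ and $t^{i-1}=\hat t^{\,i}-\ab(b_i')$, Equation~\eqref{eq:W} gives
\[
\Hs(t^i+\bar h_y)(s)-\Hs(t^{i-1}+\bar h_y)(s)=\hat W_y^i(b_i)-\hat W_y^i(b_i').
\]

Let $X(\omega)=h_s(0)-\langle h_s(y)\rangle_\ell$. Up to a function of $\Sigma$, it equals $H_0(s)-\langle H_y(s)\rangle_\ell$. As $H^n(s)-H^0(s)=Q$, we obtain on $\Good$
\[
X(\omega^n)-X(\omega^0)=Q-\sum_{i=1}^n\big\langle\hat W_y^i(b_i)-\hat W^i_y(b_i')\big\rangle_\ell .
\]
The vertex $b_i'$ depends on the weights, but Proposition~\ref{prop:avg} is uniform over $\Omega$. So the sum has $L^2$ norm at most $\delta^{-C}\ell^{-c}$, which is less than one for $\delta=\ell^{-c'}$ with $c'$ small. The variables $X(\omega^n)$ and $X(\omega^0)$ both have the law of $X$. By Proposition~\ref{prop:mart},
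\[
2\sqrt{\Var X}\ \ge\ \|X(\omega^n)-X(\omega^0)\|_2\ \ge\ c\log\ell-1 .
\]
This is the second inequality of Point 2. The first one is convexity of the variance.\qed

\end{document}
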